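\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmnn}{Theorem}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}

\title{Parabolic Subgroups of Orthogonal Groups and the Torsion Cohomology of Arithmetic Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $\Lambda$ be an even lattice of signature $(n,1)$ with $n\geq4$, and let $L$ be its orthogonal sum with a hyperbolic plane. The maximal integral parabolic subgroups of orthogonal groups were determined by Zemel \cite{Z}, with a view towards the boundary of orthogonal Shimura varieties. The one associated with an isotropic line in the hyperbolic plane is the semi-direct product $\Lambda\rtimes\Gamma_{\Lambda}$, where $\Gamma_{\Lambda}$ is the discriminant kernel. Hence the boundary of the Shimura variety of $L$ contains a torus bundle over an arithmetic hyperbolic $n$-manifold $Y$. Up to commensurability, every non-compact arithmetic hyperbolic $n$-manifold appears in this way. In this paper we use this boundary component to study the cohomology of $Y$ modulo a prime $p$.

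There are two basic conjectures about such cohomology groups. The first, formulated for $\GL_{N}$ by Ash \cite{As}, asserts that their Hecke eigenvalues come from Galois representations. The second, due to Calegari and Geraghty \cite{CG}, asserts that the eigenvalues coming from an irreducible Galois representation occur only in the degrees where tempered automorphic forms have cohomology. For $Y$ these are the degrees $i$ with $\big|i-\frac{n}{2}\big|\leq\frac{1}{2}$. Some condition on the eigenvalues is necessary, since totally geodesic cycles produce many classes in other degrees (see \cite{BMM}). Moreover, neither question reduces to characteristic 0, since the torsion can be very large (see \cite{BV} and \cite{MuR}).

The first conjecture was proved for $\GL_{N}$ over totally real and CM fields by Scholze \cite{Sc}. The second one has been studied mostly for Shimura varieties, where algebraic geometry is available, by Lan--Suh \cite{LS}, Caraiani--Scholze \cite{CS}, Yang--Zhu \cite{YZ}, and others. Beyond that case it is elementary for hyperbolic 3-manifolds, and Gholami \cite{Gh} has obtained a result for $\GL_{2}$ over CM fields using a unitary Shimura variety. We are not aware of an earlier result on either conjecture for hyperbolic manifolds of arbitrary dimension.

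\smallskip

For stating our results, write $n+1=2m+\delta$ with $\delta\in\{0,1\}$, and assume that $p\nmid2\det\Lambda$. Let $Y_{K}$ be the hyperbolic manifold of a neat level $K$. Let $E_{\lambda}$ be the $p$-adically integral local system of highest weight $\lambda_{1}\geq\ldots\geq\lambda_{m}\geq0$, and let $\overline{E}_{\lambda}$ be its reduction. Every good prime $\ell$ has a Hecke polynomial $P_{\ell}$ of degree $2m$. A maximal ideal $\mm$ of the Hecke algebra is \emph{generic} if, for one good prime $\ell$ at which the group splits, no two roots of $P_{\ell}$ modulo $\mm$ have ratio $\ell$. A Galois representation is \emph{attached} to $\mm$ if the Frobenius elements have the characteristic polynomials $P_{\ell}$ modulo $\mm$.
\begin{thmnn}
If $p>12n+15$, then for every $K$ and $\lambda$, every generic maximal ideal occurring in $H^{*}(Y_{K},\overline{E}_{\lambda})$ has an attached representation $\bar{\rho}:G_{\Q}\to\GL_{2m}(\overline{\F}_{p})$.
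\end{thmnn}
This is Theorem \ref{Galois}. Our main result concerns the second conjecture.
\begin{thmnn}
Assume that $n$ is even or that $\lambda_{m}\neq0$, that $K$ is prime to $p$, and that $p>6\lambda_{1}+9n+18$. Let $\bar{\rho}$ be attached to $\mm$. Assume that $\bar{\rho}$ is absolutely irreducible, that the commutator subgroup of its image contains an element with distinct eigenvalues, and that one of the following holds:
\begin{enumerate}[$(a)$]
\item $\bar{\rho}|_{G_{\Q_{p}}}$ has a crystalline lift with the Hodge--Tate weights determined by $\lambda$.
\item $\lambda_{i}-\lambda_{i+1}\geq2$ for every $i<m$, and $\lambda_{m}\geq2$.
\end{enumerate}
Then $H^{i}(Y_{K},\overline{E}_{\lambda})_{\mm}=0$ unless $\big|i-\frac{n}{2}\big|\leq\frac{1}{2}$. For even $n$ the integral cohomology at $\mm$ is torsion-free and lies in degree $\frac{n}{2}$. For odd $n$ it is finite and lies in degree $\frac{n+1}{2}$.
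\end{thmnn}
This combines Theorem \ref{main} with Corollary \ref{integral}. The bound on $p$ does not depend on the level, and trivial coefficients are allowed in every even dimension. Condition $(a)$ is the expected local-global compatibility at $p$, and it holds whenever $\mm$ comes from an automorphic form of weight $\lambda$ and level prime to $p$. We do not prove the second theorem for odd $n$ with $\lambda_{m}=0$, because the Galois representations that we would need then have a repeated Hodge--Tate weight. Compact manifolds are not accessible to the method.

\smallskip

The proof runs as follows. Let $f$ be a class of degree $i$ on $Y_{K}$, and set $j=n+1-i$. Using the $j$th cohomology of the torus we place $f$, twisted by a Dirichlet character $\chi$, in the middle degree of the Shimura variety. We choose a weight for which this boundary class must lift to the interior cohomology in characteristic 0. The resulting congruence produces extensions of $\chi$ by $\bar{\rho}$, and we show that at $p$ they lie in a subspace of dimension at most $j$. When $i$ is above the middle range, the associated Selmer group has non-positive Euler characteristic. A suitable variation of $\chi$ then makes the congruence arbitrarily deep while the Selmer group stays bounded, and this is a contradiction.

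The use of the boundary for constructing Galois representations goes back to a suggestion of Clozel, carried out in \cite{HLTT} and \cite{Sc}. Shifting boundary classes into the middle degree is an idea from \cite{ACC} (see also \cite{AHTW}). The passage from congruences to Selmer groups is the method of \cite{Ri} and \cite{MW}, in the form given in \cite{BC}, and the control of Selmer groups under twists is modeled on \cite{MR}. The new ingredients are the choice of the weight, the local bound in Proposition \ref{local}, and their use for proving a vanishing theorem. We rely on the theorem of \cite{YZ} and on the endoscopic classification, both recalled in Section \ref{Boundary}.

\smallskip

There are four sections. Section \ref{Boundary} describes the boundary component and states the results that we quote. Section \ref{Congruences} constructs the congruences and the Galois representations. Section \ref{Local} bounds the extensions at $p$, and Section \ref{Selmer} proves the vanishing theorem.

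\section{The Parabolic Subgroup and its Boundary Component \label{Boundary}}

This section fixes the notation and recalls the known facts that are used below.

\medskip

Set $d=n+1=2m+\delta$ and $q_{0}=\big\lfloor\frac{n}{2}\big\rfloor=m-1+\delta$. Let $H=\SO(\Lambda)$ and $G=\SO(L)$. We fix a prime $p\nmid2\det\Lambda$ and a sufficiently large finite extension of $\Q_{p}$, with ring of integers $\OO$, uniformizer $\varpi$, and residue field $\F$. The cyclotomic character $\varepsilon$ has Hodge--Tate weight 1, and $\omega$ is its reduction. Frobenius elements are arithmetic, and we identify Dirichlet characters with characters of $G_{\Q}$.

For a neat open subgroup $K\subseteq\SO(\Lambda\otimes\widehat{\Z})$ we set
\[Y_{K}=H(\Q)\backslash\big(\{y\in\Lambda_{\R}\,|\;y^{2}=-1\}\times H(\A_{f})\big)/K.\]
This is a finite union of orientable hyperbolic $n$-manifolds, and $y\mapsto-y$ defines an involution $\iota$ of it that commutes with the Hecke operators. Local systems are defined by representations of the component of $K$ at $p$. The subscript $!$ denotes the image of $H^{*}_{c}$ in $H^{*}$.

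Let $E_{\lambda}$ be the Weyl module of $H$ over $\OO$ of highest weight $\lambda$, and set $\overline{E}_{\lambda}=E_{\lambda}/\varpi$. When $d$ is even, the sign of $\lambda_{m}$ depends on the identification of $H_{\OO}$ with the split group, so that we may assume $\lambda_{m}\geq0$. The Hodge--Tate weights determined by $\lambda$ are
\[\mathrm{HT}(\lambda)=\big\{\tfrac{\delta}{2}\pm\big(\lambda_{i}+\tfrac{d}{2}-i\big)\big|\;1\leq i\leq m\big\}.\]

Let $S$ be a finite set of primes, containing the divisors of $2p\det\Lambda$, such that $K\supseteq H(\Z_{\ell})$ for $\ell\notin S$. For $\ell\notin S$ let $P_{\ell}(x)$ be the characteristic polynomial of $\ell^{\delta/2}$ times the Satake parameter, in the standard representation of the $L$-group. Its coefficients are Hecke operators, and $\TT$ is the $\OO$-algebra that they generate. They are self-adjoint for Poincar\'{e} duality, because the standard representation is self-dual. Generic ideals are defined as in the Introduction, with roots counted with multiplicity. An attached representation is always taken to be continuous, semi-simple, and unramified outside $S$. It satisfies $\bar{\rho}^{\vee}\cong\bar{\rho}\otimes\omega^{-\delta}$. The same definitions apply to other quadratic spaces, and we mark the objects belonging to $G$ with a tilde.

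\smallskip

Let $P\subseteq G$ be the stabilizer of an isotropic line in the hyperbolic plane, and let $t$ be the character by which $P$ acts on that line. Then $P=M\ltimes\mathcal{W}$ with $M=\GL_{1}\times H$. The unipotent radical $\mathcal{W}$ is Abelian, with Lie algebra $\mathfrak{w}\cong\Lambda\otimes t$. We need levels for which this decomposition holds integrally, as it does for the discriminant kernel in Corollary 3.6 of \cite{Z}.

Call $K$ \emph{small} if it is a product $\prod_{\ell}K_{\ell}$ and $K_{2}$ acts trivially on $\Lambda/4\Lambda$. Every $K$ has a small normal open subgroup with the same set $S$. Assume that $K$ is small. Let $\mathfrak{c}$ be a positive integer that is prime to $p$ and is divisible by a high power of every prime in $S\setminus\{p\}$, and let $S'$ be the set of prime divisors of $\mathfrak{c}p$. For $\ell\neq p$ let $\tilde{K}_{\ell}$ be the product of $K_{\ell}$ with the principal congruence subgroup of level $\mathfrak{c}$ in $\SO(L\otimes\Z_{\ell})$. Let $r\geq1$ be minimal such that $K_{p}$ contains the principal congruence subgroup of level $p^{r}$, and let $\tilde{K}_{p}$ consist of the elements of $G(\Z_{p})$ that are congruent modulo $p^{r}$ to elements of $(\Z_{p}^{\times}\times K_{p})\mathcal{W}(\Z_{p})$. Then $\tilde{K}=\prod_{\ell}\tilde{K}_{\ell}$ is neat and hyperspecial outside $S'$. Since the Levi component of an element of $P$ that is congruent to the identity is again congruent to the identity, we have
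\begin{equation}
\tilde{K}\cap P(\A_{f})=(K_{\mathfrak{c}}\times K)\ltimes\big(\tilde{K}\cap\mathcal{W}(\A_{f})\big), \label{sdprod}
\end{equation}
where $K_{\mathfrak{c}}$ is the kernel of $\widehat{\Z}^{\times}\to(\Z/\mathfrak{c})^{\times}$. If $K_{p}=H(\Z_{p})$ then $\tilde{K}_{p}$ is the parahoric subgroup lying over $P(\F_{p})$.

Let $X$ be the Shimura variety of $G$ of level $\tilde{K}$. It is of Abelian type and of complex dimension $d$. The identity coset in $P(\A_{f})\backslash G(\A_{f})/\tilde{K}$ defines an open subset $X^{P}$ of the Borel--Serre boundary $\partial X$. By Equation \eqref{sdprod}, $X^{P}$ is a bundle of real $d$-dimensional tori, with a zero section, over a space $X^{M}$. The latter is the quotient of
\begin{equation}
\big((\Z/\mathfrak{c}p)^{\times}\times Y_{K}\big)\big/\langle(-1,\iota)\rangle \label{XM}
\end{equation}
by $(\Z/p)^{\times}$. The maps $H^{*}_{c}(X^{P})\to H^{*}(\partial X)\to H^{*}(X^{P})$ and the Leray spectral sequences of $X^{P}\to X^{M}$ are equivariant for the Hecke algebra $\tilde{\TT}$ away from $S'$ (see Section 3 of \cite{NT}). Here $\tilde{\TT}$ acts on the cohomology of $X^{M}$ through the unnormalized Satake transform. As the modulus character of $P$ is $|t|^{d}$, this transform is
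\begin{equation}
\tilde{P}_{\ell}(x)\mapsto P_{\ell}(x)\big(x-\ell^{(\delta+d)/2}Z_{\ell}\big)\big(x-\ell^{(\delta-d)/2}Z_{\ell}^{-1}\big), \label{Satake}
\end{equation}
where $Z_{\ell}$ is the right translation by $\ell\in\GL_{1}(\Q_{\ell})$.

The same description applies to the boundary of $Y_{K}$. Therefore, if $\mm$ occurs in $H^{*}(\partial Y_{K},\overline{E}_{\lambda})$ then
\begin{equation}
P_{\ell}(x)\equiv P^{0}_{\ell}(x)\big(x-\eta(\ell)\big)\big(x-\ell^{\delta}\eta(\ell)^{-1}\big)\pmod{\mm} \label{Eis}
\end{equation}
for a Dirichlet character $\eta$ and the Hecke polynomials $P^{0}_{\ell}$ of an $\overline{\F}_{p}$-valued eigenfunction on a definite orthogonal group in $n-1$ variables, both unramified outside $S$.

\smallskip

We now state the two main external results. The first is the case that we need of the main theorem of \cite{YZ}.
\begin{thm}
Assume that $p$ exceeds the Coxeter number of $G$ and that $\tilde{\mm}\subseteq\tilde{\TT}$ is generic. Then for every continuous representation $B$ of $\tilde{K}_{p}$ on a finitely generated $\OO$-module we have $H^{i}(X,B)_{\tilde{\mm}}=0$ for $i<d$ and $H^{i}_{c}(X,B)_{\tilde{\mm}}=0$ for $i>d$. \label{YZ}
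\end{thm}
It is stated there for constant coefficients and any level at the coefficient prime. The form above follows by the Hochschild--Serre spectral sequence and Poincar\'{e} duality.

\begin{thm}
Let $\pi$ be a discrete automorphic representation of the special orthogonal group of a rational quadratic space of dimension $d'=2m'+\delta\geq3$. Assume that $\pi_{\infty}$ has the infinitesimal character of the representation of highest weight $\nu$, with $\nu_{m'}\neq0$ if $\delta=0$, and that the Arthur parameter of $\pi$ is generic. Then there is a semi-simple representation $r_{\pi}:G_{\Q}\to\GL_{2m'}(\overline{\Q}_{p})$ with the following properties:
\begin{enumerate}[$(i)$]
\item At an odd prime $\ell\neq p$ where $\pi$ is unramified, $r_{\pi}$ is unramified, and the characteristic polynomial of Frobenius is the Hecke polynomial of $\pi$.
\item At $p$ it is de Rham, with Hodge--Tate weights $\frac{\delta}{2}\pm\big(\nu_{i}+\frac{d'}{2}-i\big)$. The Frobenius semi-simplification of its Weil--Deligne representation is an unramified twist of the parameter of $\pi_{p}$.
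\item Complex conjugation has trace 0.
\end{enumerate}
The Arthur parameter is generic if no two of the weights in $(ii)$ differ by 1, and also if for infinitely many $\ell$ the Hecke polynomial has no two roots with ratio $\ell$. \label{rpi}
\end{thm}
Indeed, by \cite{Ar}, \cite{CZ}, and \cite{I}, such $\pi$ transfers, compatibly at all places, to a sum of self-dual cuspidal representations of general linear groups. (The statements on which \cite{Ar} depends are supplied in \cite{AGIKMS} and \cite{HD}.) Each summand is regular algebraic up to twist, and has even rank because the numbers $\nu_{i}+\frac{d'}{2}-i$ are non-zero. Parts $(i)$ and $(ii)$ then follow from \cite{CH}, \cite{BLGGT}, and \cite{Ca}, and part $(iii)$ from Theorem 1.1 of \cite{CL}. The last assertion holds since the transfer of every discrete $\pi$ respects the infinitesimal character and almost all the Satake parameters \cite{Sh}.

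\section{Congruences and Galois Representations \label{Congruences}}

In this section we show that interior eigenclasses on $Y_{K}$, of any degree, are congruent to automorphic forms on $G$ of an explicit weight and level at $p$. The existence of Galois representations follows.

\medskip

Fix an integer $w\geq0$, and set
\begin{equation}
c=w+d+1,\qquad h=c+\tfrac{d+\delta}{2},\qquad R=2c+d=2h-\delta,\qquad k=R+1. \label{const}
\end{equation}
From now on we assume that $p>3k=6w+9n+18$. Let $\theta$ be the $k$th power of the Teichm\"{u}ller character. Take a dominant weight $\mu$ of $H$ with $\mu_{1}\leq w+1$. Let $\tilde{E}$ be the Weyl module of $G$ over $\OO$ of highest weight $(c,\mu)$, with the action of $\tilde{K}_{p}$ twisted by the character $\theta\circ t$ of $P(\F_{p})$. It is graded by the weights of $\GL_{1}\subseteq M$, which lie between $-c$ and $c$. The part of weight $c$ in $\tilde{E}/\varpi$ is the $\tilde{K}_{p}$-submodule
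\[B=\overline{E}_{\mu}\otimes t^{k+c}\subseteq\tilde{E}/\varpi.\]

\begin{lem}
For $1\leq j\leq d$, the weight $c-j$ of $\GL_{1}$ does not occur in the Lie algebra cohomology $H^{*}(\mathfrak{w},\tilde{E}/\varpi)$. \label{Kostant}
\end{lem}

\begin{proof}
The sum of $(c,\mu)$ and the half-sum of the positive roots pairs with every coroot to at most $R<p$. For such weights Kostant's theorem holds over $\Z_{(p)}$ by Theorem B of \cite{PT}, and hence also modulo $\varpi$. The weights that occur are therefore $b-\frac{d}{2}$, where $b$ is $\pm\big(c+\frac{d}{2}\big)$ or $\pm\big(\mu_{i}+\frac{d}{2}-i\big)$. But $c+\frac{d}{2}-j$ lies strictly between $\mu_{1}+\frac{d}{2}-1$ and $c+\frac{d}{2}$.
\end{proof}

\begin{prop}
Let $K$ be small, take $0\leq i\leq n$, and set $j=d-i$. Let $f$ be a non-zero eigenvector of $\iota$ in $H^{i}_{!}\big(Y_{K},\overline{E}_{\mu}\otimes\bigwedge^{j}\Lambda\big)$ that is killed by $\mm$. Set $A=\F[T]/(T^{s})$, and let $\chi:G_{\Q}\to A^{\times}$ be a character of conductor dividing $\mathfrak{c}p$ such that
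\[\chi|_{I_{p}}=\omega^{k+h-j}\qquad\text{and}\qquad\iota f=(-1)^{(d+\delta)/2}\chi(-1)f.\]
Consider the homomorphism $\Phi:\tilde{\TT}\to A$ given by
\[\tilde{P}_{\ell}(x)\mapsto\big(P_{\ell}(x)\bmod\mm\big)\big(x-\chi(\ell)\big)\big(x-\ell^{\delta}\chi(\ell)^{-1}\big),\]
and assume that $\tilde{\mm}=\Phi^{-1}(TA)$ is generic. Then $\Phi$ factors through the image $\mathcal{T}$ of $\tilde{\TT}$ in $\mathrm{End}\big(H^{d}_{!}(X,\tilde{E})_{\tilde{\mm}}\big)$, and $\mathcal{T}$ is a finite flat local $\OO$-algebra. \label{lift}
\end{prop}

\begin{proof}
The $j$th cohomology of the fibers of $X^{P}\to X^{M}$ with coefficients in $B$ is the local system $B^{j}=\overline{E}_{\mu}\otimes\bigwedge^{j}\Lambda\otimes t^{k+c-j}$. The character $z=\chi\omega^{-(d+\delta)/2}$ has the component $\omega^{k+c-j}$ at $p$, and its parity is the sign of $f$. By Equation \eqref{XM}, the product $z^{-1}\otimes f$ is an element of $H^{i}_{!}(X^{M},B^{j})\otimes A$. It generates a free $A$-module, on which $Z_{\ell}$ acts by $z(\ell)$, so that $\tilde{\TT}$ acts on it through $\Phi$ by Equation \eqref{Satake}. It thus suffices to show that $H^{i}_{!}(X^{M},B^{j})_{\tilde{\mm}}$ is a subquotient of $H^{d}_{!}(X,\tilde{E})_{\tilde{\mm}}$.

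We use Lieberman's trick. Let $a$ be a positive integer that is a primitive root modulo $p$. Multiplication by $a$ on the fibers of $X^{P}$ is a proper map. Combined with the algebraic action of $a^{-1}\in\GL_{1}$ on the coefficients, it defines an operator on the cohomology of $X^{P}$ and of its fibers, with or without compact supports. This operator commutes with the maps induced by $B\subseteq\tilde{E}/\varpi$. Filtering $\tilde{E}/\varpi$ by weights yields a spectral sequence from $H^{*}(\mathfrak{w},\tilde{E}/\varpi)$ to the cohomology of a fiber, in which the operator acts on weight $b$ by $a^{-b}$. The weights lie between $-c-d$ and $c$, so that these eigenvalues are distinct.

Let $C\subseteq H^{d}_{c}(X^{P},B)$ be the generalized eigenspace of $a^{j-c}$. By Lemma \ref{Kostant} this eigenvalue does not occur in $H^{*}_{c}(X^{P},\tilde{E}/\varpi)$. Hence $C$ is contained in the $\tilde{\TT}$-module
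\[C_{0}=\ker\big(H^{d}_{c}(X^{P},B)\to H^{d}_{c}(X^{P},\tilde{E}/\varpi)\big).\]
For the coefficients $B$, the rows of the Leray spectral sequences have distinct eigenvalues. These sequences therefore degenerate, and $C$ lies in the $i$th step of the Leray filtration and maps isomorphically onto $H^{i}_{c}(X^{M},B^{j})$. It follows that $H^{i}_{!}(X^{M},B^{j})$ is a subquotient of the image of $C_{0}$ in $H^{d}(X^{P},B)$, and hence of its image $C_{1}$ in $H^{d}(\partial X,B)$.

We now localize at $\tilde{\mm}$ and apply Theorem \ref{YZ}. Let $C_{2}\subseteq H^{d}(X,B)$ be the inverse image of $C_{1}$. It maps onto $C_{1}$, since $H^{d+1}_{c}(X,B)=0$. It injects into $H^{d}(X,\tilde{E}/\varpi)$, since $H^{d-1}\big(X,(\tilde{E}/\varpi)/B\big)=0$. Its image restricts to 0 on $\partial X$ by the definition of $C_{0}$, so that it lies in $H^{d}_{!}(X,\tilde{E}/\varpi)$. The latter group is a quotient of $H^{d}_{!}(X,\tilde{E})$, since $H^{d+1}_{c}(X,\tilde{E})=0$. Finally, $H^{d}(X,\tilde{E})$ is torsion-free because $H^{d-1}(X,\tilde{E}/\varpi)=0$.
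\end{proof}

Interior cohomology in characteristic 0 is represented by square-integrable harmonic forms. Hence $\mathcal{T}$ is reduced, and each of its $\overline{\Q}_{p}$-points comes from a discrete automorphic representation $\pi$ of $G$ of weight $(c,\mu)$, unramified outside $S'$.

\begin{lem}
Assume that $K_{p}=H(\Z_{p})$ and that Theorem \ref{rpi} applies to $\pi$. Then $r_{\pi}$ becomes crystalline over $\Q_{p}(\mu_{p})$, with inertial type $\theta\oplus1^{2m}\oplus\theta^{-1}$ and Hodge--Tate weights $\{h,\delta-h\}\cup\mathrm{HT}(\mu)$. \label{type}
\end{lem}

\begin{proof}
The parahoric subgroup $\tilde{K}_{p}$ acts on some vector of $\pi_{p}$ through $\theta^{-1}\circ t$. By \cite{MP}, the Jacquet module of $\pi_{p}$ along $P$ has a constituent $\zeta\otimes\sigma$ with $\zeta|_{\Z_{p}^{\times}}=\theta^{-1}$ and $\sigma$ spherical. As $\theta^{2}\neq1$, the stabilizer of this inertial class in the Weyl group lies in the Weyl group of $M$. Parabolic induction is then an equivalence between the corresponding Bernstein blocks \cite{Ro}. Thus $\pi_{p}$ is the full induced representation, and its parameter is the sum of $\zeta$, $\zeta^{-1}$, and the unramified parameter of $\sigma$. It remains to apply part $(ii)$ of Theorem \ref{rpi}.
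\end{proof}

The residual character will always be chosen as follows.
\begin{lem}
Let $\F_{0}$ be a finite field of characteristic $p$, and let $\Sigma$ be a finite set of primes containing $p$. There are distinct primes $\ell_{0},\ell_{1}\notin\Sigma$ and a character $\bar{\chi}=\chi_{0}\chi_{1}$, having any prescribed parity and any prescribed power of $\omega$ as its restriction to $I_{p}$, such that:
\begin{enumerate}[$(i)$]
\item $\chi_{0}$ is $\F_{0}$-valued and unramified outside $\{p,\ell_{0}\}$, and $\chi_{0}(I_{\ell_{0}})=\F_{0}^{\times}$.
\item $\chi_{1}$ has conductor $\ell_{1}$, its order is a prime not dividing $|\GL_{2m}(\F_{0})|$, and $\chi_{1}(\ell)\neq1$ for every $\ell\in\Sigma$.
\end{enumerate} \label{char}
\end{lem}

\begin{proof}
Set $e=|\F_{0}^{\times}|$. A character of order $e$ and conductor $\ell_{0}$ is even if $\ell_{0}\equiv1$ and odd if $\ell_{0}\equiv1+e$ modulo $2e$, and we multiply it by the given power of $\omega$ to get $\chi_{0}$. For $\chi_{1}$ take a large prime $r$. The Chebotarev theorem for a Kummer extension of $\Q(\mu_{r})$ gives a prime $\ell_{1}\equiv1\pmod{r}$ modulo which no element of $\Sigma$ is an $r$th power.
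\end{proof}

\begin{thm}
Assume that $p>12n+15$. Then every generic maximal ideal $\mm\subseteq\TT$ with $H^{*}(Y_{K},\overline{E}_{\lambda})_{\mm}\neq0$ has an attached Galois representation. \label{Galois}
\end{thm}

\begin{proof}
By the Hochschild--Serre spectral sequence we may assume that $K$ is small, that $K_{p}$ is trivial modulo $p$, and that $\mm$ occurs in $H^{i}(Y_{K},\F)$. If $\mm$ occurs in the boundary, we use Equation \eqref{Eis}. At a sufficiently deep level at $p$, the eigenvalues on the definite group lift to characteristic 0 in any weight. We take the weight $(m-1,\ldots,1)$ and apply Theorem \ref{rpi}.

Otherwise $\mm$ occurs in $H^{i}_{!}(Y_{K},\F)$. Take $w=m-1$ and $\mu=(m,\ldots,1)$, so that $3k\leq12n+15$. As $K_{p}$ acts trivially on $\overline{E}_{\mu}\otimes\bigwedge^{j}\Lambda$, there is a class $f$ as in Proposition \ref{lift}. Let $\F_{0}$ be the residue field of $\mm$. Choose $\bar{\chi}$ by Lemma \ref{char}, with $\Sigma$ containing $S$ and a prime at which $\mm$ is generic. By part $(ii)$ of that lemma, $\tilde{\mm}$ is generic at the same prime. Proposition \ref{lift} with $A=\F$ now produces a representation $\pi$, and Theorem \ref{rpi} applies to it because no two of its weights differ by 1.

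The virtual representation $[\bar{r}_{\pi}]-[\bar{\chi}]-[\omega^{\delta}\bar{\chi}^{-1}]$ has the characteristic polynomials $P_{\ell}\bmod\mm$ at the Frobenius elements. By the theorems of Chebotarev and Brauer--Nesbitt it is invariant under $\mathrm{Gal}(\overline{\F}_{p}/\F_{0})$. Each of the two characters has at least three conjugates under this group, since the order of $\chi_{1}$ does not divide $|\F_{0}|^{2}-1$. But at most two irreducible representations can have a negative multiplicity. Hence none does, and we have a true representation. Repeating the construction with other primes $\ell_{0}$ and $\ell_{1}$ shows that it has the required properties at these two primes as well.
\end{proof}

\section{Lattices in Local Galois Representations \label{Local}}

The goal of this section is to bound the extensions that can occur in the reductions of the representations from Lemma \ref{type}. All the Galois representations here are those of $G_{\Q_{p}}$, and the constants are those of Equation \eqref{const}.

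\medskip

Write $\Gamma=\mathrm{Gal}\big(\Q_{p}(\mu_{p^{\infty}})/\Q_{p}\big)$ as $\Delta\times\overline{\langle\gamma\rangle}$, where $\Delta$ has order $p-1$ and $\varepsilon(\gamma)=1+p$. We take the Lubin--Tate coordinate $u$ on the formal multiplicative group for which $\varphi(u)=u^{p}+pu$. Then $\Delta$ acts on $u$ by the Teichm\"{u}ller character. Set $\mathfrak{S}=\OO[[u]]$, $v=u^{p-1}$, and $\xi=\varphi(u)/u=v+p$. The series $\gamma(u)/u\in\Z_{p}[[v]]$ is congruent to $1+p$ modulo $v$ and to 1 modulo $\xi$, and we have
\begin{equation}
\gamma(u)/u\equiv1+v\pmod{(p,v^{2})},\qquad\gamma(\xi)/\xi\equiv1+p\pmod{\xi}. \label{gamma}
\end{equation}

We use Wach modules in the form given in Section 3 of \cite{BB}. Let $r$ be an $\OO$-lattice in a representation that is crystalline over $\Q_{p}(\mu_{p})$, with Hodge--Tate weights $-a_{i}$ where $0\leq a_{i}\leq R$. Then its $(\varphi,\Gamma)$-module $D(r)$ is obtained by extension of scalars from a free $\mathfrak{S}$-module $\NN$ that is stable under $\varphi$ and $\Gamma$. On $\NN/u\NN$ the element $\gamma$ acts trivially, and $\Delta$ acts by the inertial type. The submodule $F=\varphi^{*}\NN$ spanned by $\varphi(\NN)$ contains $\xi^{R}\NN$, and
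\[(\NN/F)[\tfrac{1}{p}]\cong\textstyle{\bigoplus_{i}}\mathfrak{S}[\tfrac{1}{p}]/\xi^{a_{i}}.\]
We call the $a_{i}$ the \emph{exponents} of $\NN$ over $F$. We use the same word for other pairs of lattices, also modulo $\varpi$, where $\xi$ becomes $v$. A lattice of rank 1 modulo $\varpi$, of type $\theta^{e}$ and exponent $a$, corresponds to a character that equals $\omega^{ek-a}$ on inertia. For $|e|\leq1$ and $0\leq a\leq R$ this character determines both $e$ and $a$, because $p>3k$.

Assume that the type involves only $\theta^{\pm1}$ and 1. Choose a basis $(e_{i})$ of $\NN$ consisting of eigenvectors of $\Delta$, and set $f_{i}=\varphi(e_{i})$. Since $\gamma$ commutes with $\Delta$ and is trivial modulo $u$, we have $\gamma e_{i}-e_{i}\in u^{k}\NN$, and hence $\gamma f_{i}-f_{i}\in(u\xi)^{k}F$. Let $\gamma_{0}$ be the semi-linear automorphism of $F[\frac{1}{\xi}]$ that acts like $\gamma$ on $\mathfrak{S}$ and fixes every $f_{i}$. As $k>R$, the difference $\gamma-\gamma_{0}$ sends $\xi^{-R}F$ into $uF$. Therefore $\gamma_{0}$ preserves $\NN$. Unlike $\gamma$, it also preserves the span of every subset of the $f_{i}$.

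Call a $\Gamma$-stable $\F[[u]]$-lattice $M$ \emph{untwisted} if $\Gamma$ acts trivially on $M/uM$. Such a lattice is generated by $M^{\Delta}$, and $\Theta=(\gamma-1)/v$ is a linear operator on $M^{\Delta}/vM^{\Delta}$. The same definitions apply with $\gamma_{0}$ in place of $\gamma$. The following lemma is a version of familiar facts about small Hodge--Tate weights (compare \cite{GLS}).
\begin{lem}
\begin{enumerate}[$(i)$]
\item An \'{e}tale $(\varphi,\Gamma)$-module over $\F((u))$ contains at most one untwisted lattice $M$ with $v^{R}M\subseteq\varphi^{*}M\subseteq M$.
\item Let $F_{0}$ be a free $\mathfrak{S}$-module with a basis that is fixed by $\Delta$ and $\gamma_{0}$, and let $\overline{F}_{0}\subseteq M\subseteq v^{-R}\overline{F}_{0}$ be untwisted. Then the eigenvalues of $\Theta$ for $M$ are the exponents of $M$ over $\overline{F}_{0}$, taken modulo $p$.
\item If $F_{0}\subseteq\NN_{0}\subseteq\xi^{-R}F_{0}$ is free and stable under $\Delta$ and $\gamma_{0}$, then $\overline{\NN}_{0}$ is untwisted and has the same exponents as $\NN_{0}$.
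\end{enumerate} \label{Sen}
\end{lem}

\begin{proof}
For $(i)$, let $M'$ be another such lattice, and let $b\geq0$ be minimal with $M'\subseteq v^{-b}M$. Then $pb$ is minimal for the pair $\varphi^{*}M'$ and $\varphi^{*}M$, while $\varphi^{*}M'\subseteq v^{-b-R}\varphi^{*}M$. Hence $pb\leq b+R$, so that $b=0$, and we conclude by symmetry.

For $(ii)$, Equation \eqref{gamma} shows that $\Theta$ acts on $v^{-a}\overline{F}_{0}^{\Delta}/v^{1-a}\overline{F}_{0}^{\Delta}$ as the scalar $a$. Filter $M^{\Delta}/vM^{\Delta}$ by the images of $M^{\Delta}\cap v^{-a}\overline{F}_{0}$. The $a$th graded piece is a subquotient of the former space, and its dimension is the multiplicity of the exponent $a$.

For $(iii)$, the module $\NN_{0}/u\NN_{0}$ is contained in $(F_{0}/uF_{0})[\frac{1}{p}]$, so that $\Delta$ and $\gamma_{0}$ act trivially on it. Thus $(\gamma_{0}-1)/v$ acts on the free $\OO$-module $\NN_{0}^{\Delta}/\xi\NN_{0}^{\Delta}$, and it reduces to $\Theta$. The same filtration argument, with the second congruence in Equation \eqref{gamma}, shows that $\gamma_{0}$ has the eigenvalues $(1+p)^{-a}$ on this module, where $a$ runs over the exponents of $\NN_{0}$. As $v=-p$ there, the eigenvalues of $\Theta$ are these numbers $a$ modulo $p$. We conclude by part $(ii)$, since $R<p$.
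\end{proof}

If $D(\bar{\rho}\otimes\omega^{-h})$ contains a lattice $M$ as in part $(i)$, we call the exponents of $M$ over $\varphi^{*}M$ the \emph{exponents of $\bar{\rho}$}. For a weight $\mu$ we set
\[a(\mu)=\big\{\tfrac{R}{2}\pm\big(\mu_{i}+\tfrac{d}{2}-i\big)\big|\;1\leq i\leq m\big\},\]
and we list all exponents in decreasing order. When $\mu_{1}\leq w+1$, the elements of $a(\mu)$ lie strictly between $d$ and $R-d$. If $\bar{\rho}$ has a crystalline lift with the weights $\mathrm{HT}(\lambda)$, where $\lambda_{1}\leq w$, then part $(iii)$ shows that the exponents of $\bar{\rho}$ are $a(\lambda)$.

\smallskip

Now fix $1\leq j\leq q_{0}$, a representation $\bar{\rho}$ of dimension $2m$, and a character $\bar{\chi}$ with $\bar{\chi}|_{I_{p}}=\omega^{k+h-j}$. Set
\begin{equation}
\bar{\chi}'=\omega^{\delta}\bar{\chi}^{-1},\qquad U_{1}=\bar{\rho}\otimes\bar{\chi}^{-1},\qquad U_{2}=\bar{\chi}'\bar{\chi}^{-1},\qquad U=U_{1}\oplus U_{2}. \label{Udef}
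\end{equation}
\begin{prop}
Let $r$ be a lattice in a representation having the properties listed in Lemma \ref{type}, such that $r/\varpi$ is an extension of $\bar{\chi}$ by $\bar{\rho}\oplus\bar{\chi}'$.
\begin{enumerate}[$(i)$]
\item The exponents $\nu_{i}$ of $\bar{\rho}$ are defined, and $\sum_{i=1}^{2m}|\nu_{i}-a_{i}(\mu)|\leq2j$.
\item Assume that $\nu=a(\lambda)$, that these numbers are distinct, and that $\mu$ is obtained by adding 1 to the first $j$ entries of $\lambda$. Then the class of $r/\varpi$ in $H^{1}(\Q_{p},U)$ lies in a subspace $\mathcal{L}\subseteq H^{1}(\Q_{p},U_{1})$ of dimension at most $j$. This subspace depends only on $\bar{\rho}$ and $\bar{\chi}$, and its formation commutes with extensions of $\F$.
\end{enumerate} \label{local}
\end{prop}

\begin{proof}
Let $\NN$ be the Wach module of $r\otimes\varepsilon^{-h}$, whose exponents are $\{0,R\}\cup a(\mu)$. Set $D_{1}=D(\bar{\rho}\otimes\omega^{-h})$ and $D_{2}=D(\bar{\chi}'\omega^{-h})$. The two filtrations of $r/\varpi$ with top quotient $\bar{\chi}$ induce filtrations on $\overline{\NN}$, whose graded pieces have exponents between 0 and $R$. In both of them the piece of $\bar{\chi}$ has type $\theta$ and exponent $j$, and the piece of $\bar{\chi}'$ has type $\theta^{-1}$ and exponent $R-j$. The piece of $\bar{\rho}$ is therefore untwisted, and by part $(i)$ of Lemma \ref{Sen} it is the same lattice $M_{1}\subseteq D_{1}$ for both filtrations. Hence
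\begin{equation}
\overline{\NN}=\F[[u]]e_{+}\oplus M_{1}\oplus M_{2},\qquad\varphi(e_{+})=\alpha v^{j}e_{+}+y_{1}+y_{2}, \label{shape}
\end{equation}
where $M_{2}=\F[[u]]e_{-}\subseteq D_{2}$. Here $e_{+}$, $y_{1}\in M_{1}$, and $y_{2}\in M_{2}$ have type $\theta$, and after rescaling $e_{+}$ we have $\alpha\in\F^{\times}$. Lift $e_{+}$, a basis $e_{1},\ldots,e_{2m}$ of $M_{1}^{\Delta}$, and $e_{-}$ to a basis of $\NN$ consisting of eigenvectors of $\Delta$. We obtain the vectors $f_{+},f_{1},\ldots,f_{2m},f_{-}$ and the operator $\gamma_{0}$. Let $F_{0}$ be the span of $f_{1},\ldots,f_{2m}$, so that $\overline{F}_{0}=\varphi^{*}M_{1}$. Since $\gamma$ fixes the basis of $\overline{F}_{0}$ modulo $v^{p}$, the elements $\gamma$ and $\gamma_{0}$ define the same untwisted lattices between $\overline{F}_{0}$ and $v^{-R}\overline{F}_{0}$, with the same operators $\Theta$.

Project $\NN$ along $f_{+}$, and let $\NN_{1}$ be the $p$-saturation of the image inside $\xi^{-R}(F_{0}\oplus\mathfrak{S}f_{-})$. Set $\NN_{0}=\NN_{1}\cap\xi^{-R}F_{0}$. Both modules are stable under $\Delta$ and $\gamma_{0}$. Both are free, being $p$-saturated submodules of free modules over a regular local ring of dimension 2.

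After inverting $p$, the flag $\langle f_{+}\rangle\subseteq\langle f_{+},F_{0}\rangle$ induces a filtration on $\NN$ with the graded pieces $\langle\xi^{-b}f_{+}\rangle$, $\NN_{0}$, and $\langle\xi^{-b'}f_{-}\rangle$, for some $b$ and $b'$. We saw in the proof of Lemma \ref{Sen} that the exponents are read from the eigenvalues of $\gamma_{0}$ modulo $\xi$. Hence $b$, $b'$, and the exponents of $\NN_{0}$ together form $\{0,R\}\cup a(\mu)$. Now $f_{+}\in\xi^{b}\NN$, so that $b\leq j$ by Equation \eqref{shape}. The $f_{-}$-coordinate of $e_{-}$ lies in $\xi^{-b'}\mathfrak{S}$ and reduces to a unit times $v^{j-R}$, so that $b'\geq R-j$. It follows that $b=0$, that $b'=R$, and that $\NN_{0}$ has the exponents $a(\mu)$. By part $(iii)$ of Lemma \ref{Sen}, so does $\overline{\NN}_{0}\subseteq D_{1}$.

Define the degree of a lattice modulo $\varpi$ to be its length over the span of the corresponding vectors $f_{i}$, divided by $p-1$. Taking determinants we get $\deg\overline{\NN}=\deg\overline{\NN}_{1}=(m+1)R$ and $\deg\overline{\NN}_{0}=mR$. As $\deg M_{2}=R-j$, Equation \eqref{shape} gives $\deg M_{1}=mR$. Consider the untwisted lattice $M^{+}=M_{1}+\overline{\NN}_{0}$. Its $i$th exponent is at least $\max\{\nu_{i},a_{i}(\mu)\}$, and $M^{+}\oplus M_{2}\subseteq\overline{\NN}_{1}$. Therefore
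\begin{equation}
mR+\tfrac{1}{2}\textstyle{\sum_{i}}|\nu_{i}-a_{i}(\mu)|\leq\deg M^{+}\leq mR+j, \label{degree}
\end{equation}
which is part $(i)$.

In the situation of part $(ii)$ both inequalities are equalities. Thus $\overline{\NN}_{1}=M^{+}\oplus M_{2}$, and the exponents of $M^{+}$ are obtained from $\nu$ by adding 1 to $\nu_{1},\ldots,\nu_{j}$. The projection of $e_{+}$ is $-\alpha^{-1}v^{-j}(y_{1}+y_{2})$, so that
\begin{equation}
y_{1}\in v^{j}M^{+}\qquad\text{and}\qquad y_{2}\in v^{j}M_{2}. \label{ybound}
\end{equation}

We claim that $y_{1}\in u^{k}v^{j-1}M_{1}^{\Delta}$. Write $\gamma e_{+}=\beta e_{+}+z_{1}+z_{2}$, where $\beta\in1+v\F[[v]]$, $z_{1}\in u^{k}M_{1}^{\Delta}$, and $z_{2}\in M_{2}$. The relation $\gamma\varphi=\varphi\gamma$ gives
\[\gamma y_{1}-\varphi(\beta)y_{1}=\varphi(z_{1})-\alpha\gamma(v)^{j}z_{1},\qquad\text{hence}\qquad(\gamma-1)y_{1}\in u^{k}v^{j}M_{1}^{\Delta}.\]
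Suppose that $y_{1}=u^{k}v^{e}y$ with $0\leq e\leq j-2$ and $y\in M_{1}^{\Delta}\setminus vM_{1}^{\Delta}$. By Equation \eqref{gamma}, the leading term of $(\gamma-1)y_{1}$ is $u^{k}v^{e+1}(k-e+\Theta)y$, and it must vanish. This is impossible, since the eigenvalues $k-e+\nu_{i}$ lie strictly between 0 and $p$.

We may thus write $y_{1}=u^{k}v^{j-1}y$. By Equation \eqref{ybound}, the class of $y$ lies in the $\Theta$-stable subspace $(M_{1}^{\Delta}\cap vM^{+})/vM_{1}^{\Delta}$. Let $y'$ represent an eigenvector in this subspace, with the eigenvalue $\nu_{i}$. Then $M_{1}+\F[[u]]v^{-1}y'$ is an untwisted sublattice of $M^{+}$. Its eigenvalues, and hence its exponents, are those of $M_{1}$ with $\nu_{i}$ replaced by $\nu_{i}+1$. Comparing with the exponents of $M^{+}$ gives $i\leq j$. So the class of $y$ lies in the sum $\mathcal{E}\subseteq M_{1}^{\Delta}/vM_{1}^{\Delta}$ of the eigenlines of $\nu_{1},\ldots,\nu_{j}$.

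As an extension of $\varphi$-modules, the class of $r/\varpi$ is represented by $y_{1}+y_{2}$ modulo the image of $\varphi-\alpha v^{j}$. Let $M^{\theta}$ be the part of type $\theta$ in $M_{1}\oplus M_{2}$. We have $\varphi(M^{\theta})\subseteq v^{k}M^{\theta}$ and $k>j$, so that $\varphi-\alpha v^{j}$ maps $M^{\theta}$ onto $v^{j}M^{\theta}$. Therefore the class lies in the image of the $j$-dimensional space $u^{k}v^{j-1}\mathcal{E}$. Finally, $H^{0}(\Q_{p},U)=0$, since the lattice of $\bar{\chi}$ has type $\theta$ while $M_{1}$ and $M_{2}$ do not involve this type. Hence restriction from $\Q_{p}$ to $\Q_{p}(\mu_{p^{\infty}})$ is injective on $H^{1}(\Q_{p},U)$, which means that a class is determined by its $\varphi$-module. We take $\mathcal{L}$ to be the space of the classes that lie in the image of $u^{k}v^{j-1}\mathcal{E}$.
\end{proof}

Proposition \ref{local} concerns a single lattice, while we shall need it in a family. By \cite{K}, the framed deformation ring of $\bar{\chi}\oplus\bar{\rho}\oplus\bar{\chi}'$ has a reduced $\OO$-flat quotient $R_{p}$ whose $\overline{\Q}_{p}$-points are exactly the lifts with the properties from Lemma \ref{type}. Let $\nn_{p}$ be its maximal ideal. Let $b_{p}(g)\in R_{p}^{2m+1}$ be the first column of the universal matrix, without its diagonal entry, and let $J_{p}$ be the ideal generated by all the entries of the $b_{p}(g)$. Then $b_{p}\bar{\chi}^{-1}$ defines a cocycle with values in $U\otimes(J_{p}/\nn_{p}J_{p})$. Every linear form $l$ on the finite-dimensional space of cocycles $Z^{1}(\Q_{p},U)$ thus gives an element $l(b_{p})\in J_{p}/\nn_{p}J_{p}$.
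\begin{cor}
Under the assumptions of part $(ii)$ of Proposition \ref{local}, let $l$ vanish on the cocycles whose classes lie in $\mathcal{L}$. Then $l(b_{p})$ is nilpotent in the graded ring $\bigoplus_{e\geq0}J_{p}^{e}/\nn_{p}J_{p}^{e}$. \label{nilp}
\end{cor}

\begin{proof}
The Proj of this ring is the fiber, over the closed point, of the blow-up of $\mathrm{Spec}\,R_{p}$ along $J_{p}$. It suffices to show that $l(b_{p})$ vanishes at each of its closed points. In the local ring of the blow-up at such a point, $J_{p}$ is generated by one element $\beta$, and $p\beta$ is not a zero divisor. Hence this ring has a local homomorphism, not killing $\beta$, to the ring of integers of a finite extension of $\OO[\frac{1}{p}]$. Conjugate the resulting representation by the diagonal matrix that divides $b_{p}$ by $\beta$. We get a lattice whose reduction is the extension of $\bar{\chi}$ by $\bar{\rho}\oplus\bar{\chi}'$ that is defined by the value of $b_{p}/\beta$ at our point. Its class lies in $\mathcal{L}$ by Proposition \ref{local}.
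\end{proof}

\section{Selmer Groups and Vanishing of Cohomology \label{Selmer}}

We now prove the main theorem. We first construct twists for which the relevant Selmer groups remain small, and then compare them with the congruences from Section \ref{Congruences}.

\medskip

Let $\bar{\rho}:G_{\Q}\to\GL_{2m}(\F_{0})$ be absolutely irreducible and attached to $\mm$. Assume that $\bar{\rho}(\tau)$ has distinct eigenvalues for some $\tau\in\mathrm{Gal}(\overline{\Q}/\Q^{\mathrm{ab}})$. This is the condition on the commutator subgroup from the Introduction. Approximating $\tau$ by Frobenius elements of primes $\ell\equiv1\pmod{p}$ at which $H$ splits, we see that the eigenvalues form $m$ pairs of inverses. Hence none of them is $\pm1$. We fix one eigenvalue $\alpha_{0}$, which we may assume to lie in $\F_{0}$.

Let $\bar{\chi}$ be as in Lemma \ref{char} with $\Sigma=S$, and set $S_{0}=S\cup\{\ell_{0},\ell_{1}\}$. Define the global representations $U_{1}$ and $U_{2}$ by Equation \eqref{Udef}.
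\begin{lem}
Let $\mathcal{L}_{1}\subseteq H^{1}(\Q_{p},U_{1})$ satisfy $\dim\mathcal{L}_{1}\leq\dim H^{0}(\R,U_{1})$, and set $\mathcal{L}_{2}=0$. For every $s\geq2$ there are a set $Q$ of primes outside $S_{0}$, whose cardinality is independent of $s$, and a surjective character
\[\psi:G_{\Q}\to\langle1+T\rangle\subseteq\big(\F[T]/(T^{s})\big)^{\times},\]
unramified outside $Q$, with the following property. For $e\in\{1,2\}$, let a class in $H^{1}(\Q,U_{e})$ be unramified outside $S_{0}\cup Q$ and lie in $\mathcal{L}_{e}$ at $p$. If it lifts to the cohomology of $U_{e}\otimes\psi^{-e}$ modulo $T^{2}$, then it is zero. \label{twist}
\end{lem}

\begin{proof}
Let $\mathrm{Sel}_{e}$ be the group of the classes that are unramified outside $S_{0}$ and lie in $\mathcal{L}_{e}$ at $p$, and let $\mathrm{Sel}_{e}^{*}\subseteq H^{1}\big(\Q,U_{e}^{\vee}(1)\big)$ be the dual Selmer group. For $p\neq\ell\in S_{0}$ the module $U_{e}^{\vee}(1)$ has no invariants under $G_{\Q_{\ell}}$. Indeed, for $\ell\in S$ the order of every Frobenius eigenvalue is divisible by the order of $\chi_{1}$, and at $\ell_{0}$ and $\ell_{1}$ inertia acts by a non-trivial character. Thus $H^{2}(\Q_{\ell},U_{e})=0$, and the Greenberg--Wiles formula gives
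\[\dim\mathrm{Sel}_{e}-\dim\mathrm{Sel}_{e}^{*}=\dim\mathcal{L}_{e}-\dim H^{0}(\Q_{p},U_{e})-\dim H^{0}(\R,U_{e})\leq0.\]

For $a\in\F_{0}^{\times}$ choose $\sigma_{a}\in I_{\ell_{0}}$ with $\bar{\chi}(\sigma_{a})=a$. Set $g_{0}=\sigma_{\alpha_{0}}$, $g_{1}=\tau\sigma_{\alpha_{0}}$, and $g_{2}=\sigma_{-1}$. All three act trivially on $\mu_{p^{\infty}}$. For $e\in\{1,2\}$, the number 1 is a simple eigenvalue of $g_{e}$ on $U_{e}$, and it is not an eigenvalue of the other two elements there. Let $\Omega$ be the field cut out by $\bar{\rho}$, $\bar{\chi}$, and $\mu_{p^{s}}$. Say that a prime outside $S_{0}$ has \emph{kind} $e$ if its Frobenius in $\mathrm{Gal}(\Omega/\Q)$ is conjugate to $g_{e}$. At a prime of kind $e\in\{1,2\}$, the unramified cohomology groups of $U_{e}$ and of $U_{e}^{\vee}(1)$ are 1-dimensional. At a prime of any other kind, $H^{1}(\Q_{\ell},U_{e})=0$.

Given non-zero classes $x\in\mathrm{Sel}_{e}$ and $y\in\mathrm{Sel}_{e}^{*}$, there are infinitely many primes of kind $e$ at which both are non-zero. To see this, note that $g_{0}$ is central in $\mathrm{Gal}(\Omega/\Q)$ and acts on $U_{e}$ by a scalar other than 1. Hence $x$ restricts to a non-zero homomorphism on $G_{\Omega}$, whose image spans $U_{e}$ by irreducibility. The elements $\sigma\in G_{\Omega}$ for which $x(\sigma g_{e})=x(\sigma)+x(g_{e})$ lies in $(g_{e}-1)U_{e}$ therefore form a set of measure at most $\frac{1}{p}$. The same holds for $y$, and the Chebotarev theorem yields the primes.

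Applying this repeatedly to classes that vanish at the primes already chosen, we find a set $Q_{e}$ of $\dim\mathrm{Sel}_{e}$ primes of kind $e$ with two properties. The group $\mathrm{Sel}_{e}$ injects into the sum of its unramified local groups at $Q_{e}$, and $\mathrm{Sel}_{e}^{*}$ surjects onto the corresponding sum for $U_{e}^{\vee}(1)$. Let $Q$ consist of $Q_{1}$, $Q_{2}$, and one prime of kind 0. By Poitou--Tate duality, the surjectivity implies that allowing ramification at $Q$ does not enlarge $\mathrm{Sel}_{e}$.

Let $\psi$ be a product of surjective characters $(\Z/\ell)^{\times}\to\langle1+T\rangle$, one for each $\ell\in Q$, and write $\psi\equiv1+\psi_{1}T$ modulo $T^{2}$. A class $x$ as in the statement lies in $\mathrm{Sel}_{e}$, and the existence of the lift means that $x\cup\psi_{1}=0$. At $\ell\in Q_{e}$ the class $\psi_{1}$ is ramified and $\ell\equiv1\pmod{p}$, so that the cup product with $\psi_{1}$ is injective on unramified classes. Hence $x$ vanishes at every prime of $Q_{e}$, and therefore $x=0$.
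\end{proof}

\begin{thm}
Assume that $n$ is even or that $\lambda_{m}\neq0$, that $K\supseteq H(\Z_{p})$, and that $p>6\lambda_{1}+9n+18$. Let $\bar{\rho}$ be attached to $\mm$ and absolutely irreducible, and assume that the commutator subgroup of its image contains an element with distinct eigenvalues. Assume in addition one of the following:
\begin{enumerate}[$(a)$]
\item $\bar{\rho}|_{G_{\Q_{p}}}$ has a crystalline lift with the Hodge--Tate weights $\mathrm{HT}(\lambda)$.
\item $\lambda_{i}-\lambda_{i+1}\geq2$ for every $i<m$, and $\lambda_{m}\geq2$.
\end{enumerate}
Then $H^{i}_{c}(Y_{K},\overline{E}_{\lambda})_{\mm}=H^{i}(Y_{K},\overline{E}_{\lambda})_{\mm}$, and this group vanishes unless $q_{0}\leq i\leq n-q_{0}$. \label{main}
\end{thm}

\begin{proof}
If $\mm$ occurred in the boundary of $Y_{K}$, then by Equation \eqref{Eis} the number $\eta(\tau)=1$ would be an eigenvalue of $\bar{\rho}(\tau)$. This gives the first assertion. Our assumptions also hold for the dual of $E_{\lambda}$, so that by Poincar\'{e} duality the vanishing above $n-q_{0}$ is equivalent to the vanishing below $q_{0}$. The latter descends from a normal subgroup by the Hochschild--Serre spectral sequence. We may thus take $K$ to be small, and assume towards a contradiction that $\mm$ kills a non-zero eigenvector $f\in H^{i}_{!}(Y_{K},\overline{E}_{\lambda})$ of $\iota$ for some $i>n-q_{0}$. Then $j=d-i$ satisfies $1\leq j\leq q_{0}$.

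\smallskip

\emph{The residual data.} Take $w=\lambda_{1}$. Choose $\bar{\chi}$ as above, with the parity and the restriction to $I_{p}$ that are required in Proposition \ref{lift}, and enlarge $\OO$ once and for all to contain its values. Take $\sigma\in I_{\ell_{1}}$ with $\chi_{1}(\sigma)\neq1$. Then $\tau\sigma$ has distinct eigenvalues on $\bar{r}=\bar{\chi}\oplus\bar{\rho}\oplus\bar{\chi}'$. Hence there are infinitely many primes $\ell\equiv1\pmod{p}$ at which $G$ splits and Frobenius has distinct eigenvalues on $\bar{r}$. So the ideals $\tilde{\mm}$ and the Arthur parameters that appear below are all generic.

Let $\mu$ be a dominant weight, with $\mu_{m}\neq0$ if $n$ is odd, that is obtained by adding $\pm1$ to $j$ of the entries of $\lambda$. Since $\lambda-\mu$ is an extremal weight of $\bigwedge^{j}\Lambda$, the representation $E_{\lambda}$ occurs in $E_{\mu}\otimes\bigwedge^{j}\Lambda$ in characteristic 0. All the highest weights involved lie in the lowest alcove, so that $\overline{E}_{\lambda}$ is a direct summand of $\overline{E}_{\mu}\otimes\bigwedge^{j}\Lambda$. Proposition \ref{lift} with $A=\F$ and Lemma \ref{type} thus give a representation $r_{\pi}$ with semi-simplified reduction $\bar{r}$. After extending the coefficients, it has a lattice whose reduction is $\bar{r}$ itself.

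We draw two conclusions. First, complex conjugation has trace 0 on $r_{\pi}$, so that each of its eigenvalues has multiplicity $m+1$ in $\bar{r}$. As $\bar{\chi}'(-1)=(-1)^{\delta}\bar{\chi}(-1)$, we get
\begin{equation}
\dim H^{0}(\R,U_{1})=m-1+\delta=q_{0}\geq j. \label{odd}
\end{equation}
Second, the exponents $\nu$ of $\bar{\rho}$ are $a(\lambda)$. In case $(a)$ this was noted after Lemma \ref{Sen}. In case $(b)$, part $(i)$ of Proposition \ref{local} applies to every choice of $j$ entries and of $j$ signs. The isomorphism $\bar{\rho}^{\vee}\cong\bar{\rho}\otimes\omega^{-\delta}$ and part $(i)$ of Lemma \ref{Sen} show that $\nu$ is symmetric about $\frac{R}{2}$, so that $\sum_{e=1}^{m}|\nu_{e}-a_{e}(\mu)|\leq j$. If $\nu_{e}\neq a_{e}(\lambda)$ for some $e\leq m$, choose $j$ entries including the $e$th one, and choose the signs so as to move each of them away from $\nu$. Then the sum exceeds $j$, which is impossible.

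From now on $\mu$ is obtained by adding 1 to the first $j$ entries of $\lambda$, and $\mathcal{L}$ is the space from Proposition \ref{local}. By Corollary \ref{nilp} there is an integer $N\geq1$ such that every product of $N$ of the elements $l(b_{p})$ considered there vanishes. By Equation \eqref{odd}, Lemma \ref{twist} applies with $\mathcal{L}_{1}=\mathcal{L}$. Take $s$ large, let $Q$ and $\psi$ be as in that lemma, and set $A=\F[T]/(T^{s})$, $\chi=\bar{\chi}\psi$, and $\chi'=\omega^{\delta}\chi^{-1}$. As $\psi$ is even and unramified at $p$, Proposition \ref{lift} gives a homomorphism $\Phi:\mathcal{T}\to A$, with $S'=S_{0}\cup Q$. The integer $N$ does not depend on $s$.

\smallskip

\emph{A family of representations.} The traces of the $r_{\pi}$ form a pseudocharacter with values in $\mathcal{T}$. Its reduction $\mathrm{tr}\,\bar{r}$ is multiplicity-free, and its image under $\Phi$ is $\chi+\mathrm{tr}\,\bar{\rho}+\chi'$. We apply Theorem 1.4.4 and Proposition 1.5.1 of \cite{BC}. They show that the product of the $r_{\pi}$ can be written over $\mathcal{T}[\frac{1}{p}]$ in blocks of sizes $1$, $2m$, and $1$, indexed by $0$, $1$, and $2$, with the following properties. The image of $\mathcal{T}[G_{\Q}]$ consists of all the matrices whose block $(a,b)$ has entries in a certain finitely generated module $I_{ab}\subseteq\mathcal{T}[\frac{1}{p}]$, where $I_{aa}=\mathcal{T}$. For $a\neq b$, the ideal $I_{ab}I_{ba}$ is killed by $\Phi$. The images of the diagonal blocks under $\Phi$ are representations isomorphic to $\chi$, $\bar{\rho}\otimes A$, and $\chi'$. Moreover, in each field factor of $\mathcal{T}[\frac{1}{p}]$ the module $I_{ab}$ vanishes if and only if $I_{ba}$ does, since $r_{\pi}$ is semi-simple.

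Set $y_{0}=1$, and let $y_{1}$ and $y_{2}$ be variables. Conjugate the representation so that its block $(a,b)$ is multiplied by $y_{a}/y_{b}$. It is then defined over the graded $\mathcal{T}$-subalgebra of $\mathcal{T}[\frac{1}{p}][y_{1}^{\pm1},y_{2}^{\pm1}]$ that is generated by the modules $I_{ab}y_{a}/y_{b}$. A product of off-diagonal generators that has degree 0 lies in $\sum_{a\neq b}I_{ab}I_{ba}$. Hence $\Phi$ extends to this algebra, by sending all the non-zero degrees to 0. Let $(\mathcal{R},\nn)$ be its completion at the inverse image of $TA$.

The ring $\mathcal{R}$ is Noetherian, reduced, and $\OO$-flat, and it carries a lift $r$ of $\bar{r}$, unramified outside $S'$. The map $\Phi:\mathcal{R}\to A$ is surjective, as $1+T$ is a value of $\chi$. After a change of basis in the middle block we thus have $\Phi\circ r=\chi\oplus(\bar{\rho}\otimes A)\oplus\chi'$. At every $\overline{\Q}_{p}$-point of $\mathcal{R}$, the representation $r$ is conjugate to some $r_{\pi}$. Therefore $r|_{G_{\Q_{p}}}$ is induced by a homomorphism $R_{p}\to\mathcal{R}$.

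Let $b(g)$ be the first column of $r(g)$ without its diagonal entry, and let $J\subseteq\nn$ be the ideal generated by all the entries of the $b(g)$. We claim that $J$ contains a power of $p$. Otherwise $I_{10}$ and $I_{20}$ would both vanish in some factor of $\mathcal{T}[\frac{1}{p}]$, and some $r_{\pi}$ would contain a character lifting $\bar{\chi}$. The twist of this character by $\varepsilon^{-h}$ would have the exponent $j$, which does not belong to $\{0,R\}\cup a(\mu)$. It follows that $J^{N}$ is a faithful $\mathcal{R}$-module, so that its Fitting ideal is 0. By base change,
\begin{equation}
\mathrm{Fitt}_{A}(J^{N}\otimes_{\mathcal{R}}A)=0. \label{Fitt}
\end{equation}

\smallskip

\emph{The contradiction.} Set $\mathcal{J}=J\otimes_{\mathcal{R}}A$, so that $\mathcal{J}/T\mathcal{J}=J/\nn J$. The function $b\chi^{-1}$ is a cocycle with values in
\[\mathcal{J}\otimes_{A}\big((U_{1}\otimes\psi^{-1})\oplus(U_{2}\otimes\psi^{-2})\big).\]
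Every linear form $\phi$ on $J/\nn J$ thus defines a class $x_{\phi}\in H^{1}(\Q,U)$, unramified outside $S'$. This class vanishes only if $\phi=0$. Indeed, for $\phi\neq0$ the associated extension is a quotient of the $\mathcal{R}[G_{\Q}]$-module $\mathcal{R}\oplus J^{\oplus(2m+1)}$, and the projection onto the first coordinate lies in the image of $\mathcal{R}[G_{\Q}]$. A splitting must therefore be the first coordinate line, which forces $\phi$ to kill all the entries of the $b(g)$. As the cardinality of $Q$ is fixed, we deduce that $\dim J/\nn J$ is bounded by a constant $N'$ that does not depend on $s$.

Let $\mathcal{J}_{0}\subseteq J/\nn J$ be the image of the submodule $\mathcal{J}[T]$ of the elements killed by $T$. Let $\mathcal{J}_{1}\subseteq J/\nn J$ be the span of the images of the elements $l(b_{p})$ from Corollary \ref{nilp}. If $\phi$ vanishes on $\mathcal{J}_{1}$ then $x_{\phi}$ lies in $\mathcal{L}$ at $p$. If $\phi$ vanishes on $\mathcal{J}_{0}$ then, by writing $\mathcal{J}$ as a sum of cyclic modules, we can lift $\phi$ to an $A$-linear map $\mathcal{J}\to A/T^{2}$, so that $x_{\phi}$ lifts modulo $T^{2}$. By Lemma \ref{twist}, a form vanishing on both subspaces is 0. Hence
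\[J/\nn J=\mathcal{J}_{0}+\mathcal{J}_{1}.\]
Every product of $N$ elements of $\mathcal{J}_{1}$ vanishes in $J^{N}/\nn J^{N}$. This space is therefore spanned by products having a factor from $\mathcal{J}_{0}$. By Nakayama's Lemma, $J^{N}\otimes_{\mathcal{R}}A$ is generated by products having a factor from $\mathcal{J}[T]$, and so it is killed by $T$. It is thus a sum of at most $(N')^{N}$ copies of $A/T$, and its Fitting ideal contains $T^{(N')^{N}}$. For $s>(N')^{N}$ this contradicts Equation \eqref{Fitt}.
\end{proof}

\begin{cor}
Under the assumptions of Theorem \ref{main} the following hold:
\begin{enumerate}[$(i)$]
\item If $n$ is even then $H^{*}(Y_{K},E_{\lambda})_{\mm}$ is a free $\OO$-module, concentrated in degree $\frac{n}{2}$. In particular, if $\mm$ occurs in $H^{*}(Y_{K},\overline{E}_{\lambda})$ then it is the reduction of the eigenvalues of a discrete automorphic representation of weight $\lambda$ and level $K$.
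\item If $n$ is odd then $H^{*}(Y_{K},E_{\lambda})_{\mm}$ is finite, and it is concentrated in degree $\frac{n+1}{2}$.
\end{enumerate} \label{integral}
\end{cor}

\begin{proof}
By Theorem \ref{main}, Nakayama's Lemma, and the long exact sequence of multiplication by $\varpi$, the integral cohomology at $\mm$ is interior, vanishes outside the degrees between $q_{0}$ and $n-q_{0}$, and is torsion-free in degree $q_{0}$. This yields part $(i)$. For odd $n$ and $\lambda_{m}\neq0$ the weight is not fixed by the Cartan involution, so that there is no interior cohomology in characteristic 0 (see \cite{BW}). All the groups are then finite, and the one in degree $q_{0}$ vanishes.
\end{proof}

We conclude with two remarks about the assumptions. Suppose that $n$ is even, and that $\mm$ is the reduction of a discrete automorphic representation $\pi$ of $H$, of weight $\lambda$ and unramified at $p$. If the image of $\bar{\rho}$ is as in Theorem \ref{main}, then Theorem \ref{rpi} applies to $\pi$ and provides the lift in condition $(a)$. Hence no torsion class in the cohomology of $E_{\lambda}$, at any level prime to $p$, is congruent to $\pi$. For odd $n$, extending Theorem \ref{main} to weights with $\lambda_{m}=0$ by this method would require the conclusions of Theorem \ref{rpi} in the presence of a repeated Hodge--Tate weight. To the best of our knowledge, part $(ii)$ of that theorem is not available in this generality.

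\end{document}
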